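\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\D}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\rH}{\mathrm H}
\newcommand{\rK}{\mathrm K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
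\newcommand{\hM}{\hat M}
\newcommand{\eps}{\varepsilon}

\title[Trapped surfaces and singularities of open universes]{On trapped surfaces due to condensation of matter and singularities of open universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that a region of an initial data set which is large compared with the scale set by its matter density contains a closed outer trapped surface. This removes the untrapped boundary, or asymptotic flatness, from the black hole existence theorem of Schoen and Yau. The constant is unchanged, and a version for cubes holds in every dimension $n\ge 3$. First, we show that open data without trapped surfaces carry approximate sub- and supersolutions of Jang's equation on each compact set. Second, we combine them into a graph to which scalar curvature estimates apply. Lastly, we deduce a singularity theorem: under the null energy condition, a spacetime is null incomplete if it has a Cauchy surface with noncompact universal cover that contains one such region. No symmetry, expansion or genericity is assumed.
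\end{abstract}

\maketitle

\section{Introduction}

\subsection{Initial data sets and trapped domains}
By an \emph{initial data set} $(M,g,k)$ we mean a connected smooth manifold $M$ of dimension $n\ge 3$ without boundary, a Riemannian metric $g$, which need not be complete, and a symmetric $2$-tensor $k$. When $M$ is a spacelike hypersurface of a spacetime $(\fM,\fg)$ with future unit normal $\mathbf n$, we take $k(X,Y)=\fg(\D_X\mathbf n,Y)$, so that $\tr k>0$ means expansion. The energy and momentum densities are
\[
\mu=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big),\qquad J=\Div\big(k-(\tr k)g\big).
\]
A cosmological constant, if present, is counted in $\mu$.

A \emph{domain} is a compact $n$-dimensional submanifold $A\subset M$ with smooth nonempty boundary. Let $\nu$ be its outward unit normal and $\rH=\Div_{\pa A}\nu$ its mean curvature. The light rays leaving $A$ toward the future and toward the past have expansions
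\[
\theta^+=\rH+\tr_{\pa A}k,\qquad \theta^-=\rH-\tr_{\pa A}k .
\]
We call $A$ \emph{future trapped} if $\theta^+<0$ on $\pa A$, \emph{past trapped} if $\theta^-<0$ on $\pa A$, and \emph{trapped} in either case. Thus $\pa A$ is a closed outer trapped surface for one of the time orientations. By Penrose's theorem \cite{P}, a trapped domain in a noncompact Cauchy surface forces null geodesic incompleteness, provided the \emph{null energy condition} holds: $\Ric_\fg(v,v)\ge0$ for all null $v$.

\subsection{Condensation of matter and the boundary condition}
In 1983, R. Schoen and S.-T. Yau \cite{SY83} showed, without any symmetry, that enough matter produces a black hole. Suppose that $n=3$ and that $\mu-|J|\ge\Lambda>0$ on a region $\Omega$ whose radius, in the sense recalled in Section \ref{sec:size}, is at least $\pi\sqrt{3/(2\Lambda)}$. Their theorem gives an apparent horizon in any data set containing $\Omega$ that is asymptotically flat, or compact with \emph{untrapped boundary}:
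\begin{equation}\label{untrapped}
\rH>|\tr_{\pa}k|.
\end{equation}
Yau \cite{Y} obtained a version in which the boundary term itself contributes. Hirsch, Kazaras, Khuri and Zhang \cite{HKKZ} extended the theorem to $n\le7$ and to other measures of size, including the side lengths of a cube.

All of these results keep a boundary or asymptotic hypothesis, which supplies the barriers for Jang's equation. The hypothesis is a real restriction. In a flat Friedmann slice with Hubble rate $\mathcal H>0$ we have $k=\mathcal Hg$, and no domain satisfying \eqref{untrapped} contains a ball of radius greater than $1/\mathcal H$. So the theorem is silent in the most basic example of a large region filled with matter. In cosmological data, trapped surfaces have instead been found from spherical symmetry or near isotropy; see \cite{BMO} and \cite[Section 10.1]{HE}. Singularity theorems for inhomogeneous universes rely on other hypotheses. Senovilla \cite{Se} assumes everywhere positive expansion and a timelike convergence condition. Galloway and Vega \cite{GV} assume the strong energy condition for matter, a sign for the scalar curvature of the slice, and a spacelike past boundary. Lesourd \cite{L} assumes that past null geodesics focus. Galloway and Ling \cite{GL} need only the null energy condition, but take a closed slice that expands in every direction.

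This leaves the problem of whether the density and size of a region alone force a trapped surface. We solve it here. Let $Q$ be a cube in any initial data set of dimension $n\ge3$, with distances $\ell_1,\dots,\ell_n$ between opposite faces. We prove that if
\begin{equation}\label{cube}
\min_Q\,(\mu-|J|)>\frac{2n\pi^2}{n+1}\sum_{i=1}^n\frac1{\ell_i^2},
\end{equation}
then $Q$ itself contains a smooth trapped domain (Theorem \ref{thm:main}). For $n=3$ the same holds for any region of Schoen--Yau radius greater than $\pi\sqrt{3/(2\Lambda)}$. The constants are those of \cite{HKKZ} and \cite{SY83}, and nothing is assumed at the boundary of the region or outside it. It follows that a globally hyperbolic, null complete spacetime which obeys the null energy condition and has such a cube in a Cauchy surface must be spatially closed with finite fundamental group (Theorem \ref{thm:sing}). This extends to arbitrary inhomogeneous data the familiar fact that only positively curved Friedmann models can bounce.

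The main observation is that the two inequalities contained in \eqref{untrapped} can be treated separately, and that neither has to hold on a common boundary. If there is no past trapped domain, then Jang's equation has an approximate subsolution on each compact set. If there is no future trapped domain, it has an approximate supersolution. These two functions are unrelated, but the equation is invariant under vertical translation, so they can always be placed in the right order. To construct them we use the capillary blowdown limit of Zhao \cite{Z}, who proved in dimension three that its level sets carry surfaces of constant expansion. We need a version with a forcing term in all dimensions, and derive it by Eichmair's almost minimizing method \cite{Ei}.

In Section 2, we fix notation and solve the regularized Jang equation on a closed manifold. We then recall the Schoen--Yau inequality and the two Riemannian size estimates that we use.

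In Section 3, we compute the expansion of the boundary of a sublevel set of the blowdown limit. This boundary can be singular when $n\ge8$, so we also prove a smoothing lemma.

In Section 4, we construct the sub- and supersolutions, obtain a regularized solution with small capillary term between them, and prove the main theorem.

In Section 5, we prove the singularity theorem and apply it to flat and open universes whose density is bounded below.

\section{Preliminaries}

\subsection{Notations}
For a smooth function $f$ put $W=\sqrt{1+|\D f|^2}$ and $\eta=\D f/W$, and define
\[
\rH(f)=\Div\eta,\qquad \rK(f)=\tr k-k(\eta,\eta),\qquad \cJ(f)=\rH(f)-\rK(f).
\]
Jang's equation is $\cJ(f)=0$. We extend $k$ to $(M\times\R,g+dt^2)$ by $k(\pa_t,\cdot)=0$. Then $\cJ(f)$ is the expansion $\theta^-$ of the graph of $f$ with respect to its downward normal. The graph has induced metric $\bar g=g+df\otimes df\ge g$, and barred operators refer to $\bar g$. We will use the symmetries
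\begin{equation}\label{sym}
\cJ(f+c)=\cJ(f)\quad(c\in\R),\qquad \cJ_k(-f)=-\cJ_{-k}(f),
\end{equation}
and the following consequence of ellipticity:
\begin{equation}\label{touch}
\cJ(f_1)\le\cJ(f_2)\quad\text{at any local maximum of } f_1-f_2 .
\end{equation}
Replacing $k$ by $-k$ preserves $\mu$ and $|J|$ and exchanges future and past.

Throughout, $(\hM,g,k)$ denotes a closed initial data set. Any connected domain $N\subset M$ embeds in one: double $N$ and extend $g$ and $k$ smoothly. We call this a \emph{closed extension} of $N$. No energy condition is imposed on it.

\subsection{Properties of regularized solutions}
The regularization below is that of Schoen and Yau \cite{SY81}, with a forcing term added. A variable coefficient in the capillary term is also used by Brendle and Wang \cite{BW}.

\begin{prop}[cf. \cite{SY81}]\label{prop:exist}
Let $a,\phi\in C^\infty(\hM)$ with $a>0$. There is a unique smooth solution of
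\begin{equation}\label{reg}
\cJ(f)=af-\phi\quad\text{on }\hM .
\end{equation}
It has the following properties.
\begin{enumerate}
\item If $w$ is smooth and $\cJ(w)\ge aw-\phi$, then $w\le f$. The same holds with both inequalities reversed.
\item If $a$ is a constant $s>0$, then $|sf|+|s\D f|\le C$, where $C$ does not depend on $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply \eqref{touch} at a maximum of $w-f$, or of $f-w$. This gives (1) and uniqueness. At a maximum or minimum of $f$, the same argument shows that $|af|\le\max(|\tr k|+|\phi|)$ there.

Let $h$ be the second fundamental form of the graph and $\psi=1/W$. The Jacobi equation for vertical translations reads
\[
\bar\Delta\psi+\big(|h|^2+\Ric(\eta,\eta)\big)\psi=-W^{-2}\lan\D f,\D\rH(f)\ran .
\]
At a maximum of $|\D f|$ we have $\bar\Delta\psi\ge0$, and hence $\lan\D f,\D\rH(f)\ran\le C|\D f|$. At that point also $\D_{\D f}\eta=0$, so $|\lan\D f,\D\rK(f)\ran|\le C|\D f|$. Differentiating \eqref{reg} along $\D f$ now gives
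\[
a|\D f|\le C+|f||\D a|+|\D\phi|
\]
at that point. This proves (2), and a $C^1$ bound for general $a$.

These bounds are uniform when $(k,\phi)$ is replaced by $(\tau k,\tau\phi)$ with $0\le\tau\le1$. Higher derivatives are bounded by the standard quasilinear theory \cite[Chapters 6 and 13]{GT}. The linearized operator has zeroth order coefficient $-a<0$ and is therefore invertible. Since $f=0$ is a solution for $\tau=0$, the continuity method gives existence.
\end{proof}

The next estimate uses the hemisphere barrier of Concus and Finn \cite{CF}.

\begin{lem}\label{lem:local}
Let $r$ be smaller than the injectivity radius of $\hM$. There is a constant $C_r>0$, independent of $s$ and $\phi$, such that the solution of $\cJ(f)=sf-\phi$ satisfies
\[
sf(x)\ge\min_{\bar B_r(x)}\phi-C_r\quad\text{for all }x\in\hM .
\]
\end{lem}

\begin{proof}
Let $\rho=\dist(x,\cdot)$ and $b=\sqrt{r^2-\rho^2}$. Then $\rH(b)=-\Delta(\rho^2)/(2r)$, so $\cJ(b)\ge-C_r$ in $B_r(x)$. Since $b$ has infinite slope at $\pa B_r(x)$, the minimum of $f-b$ over $\bar B_r(x)$ is attained at an interior point $y$. By \eqref{touch}, $sf(y)\ge\phi(y)-C_r$. Finally, $f(x)\ge f(y)+r-b(y)\ge f(y)$.
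\end{proof}

\subsection{Linearization of the expansion}
Let $\Sigma$ be a hypersurface of an initial data set, with unit normal $\nu$, second fundamental form $h$ and expansion $\theta=\rH-\tr_\Sigma k$. Write $\cL\psi$ for the derivative of $\theta$ under the deformation $\psi\nu$. For $\psi>0$, the standard variation formula (see \cite{AMS}) can be written as
\begin{equation}\label{variation}
\begin{split}
\frac{\cL\psi}{\psi}={}&\tfrac12R_\Sigma-\Div_\Sigma X-|X|^2-\tfrac12|h-k|_\Sigma^2\\
&-\mu+J(\nu)-\tfrac12\theta^2-\theta\tr k ,
\end{split}
\end{equation}
where $X=k(\nu,\cdot)^\top+\D^\Sigma\log\psi$.

\begin{prop}[cf. \cite{SY81}]\label{prop:SY}
Suppose that $s>0$ and $\cJ(f)=sf$ on an open set $U\subset M$. Then for every $\varphi\in C_c^\infty(U)$,
\[
\int_U\Big(|\bar\D\varphi|^2+\tfrac12R_{\bar g}\varphi^2\Big)dV_{\bar g}\ge\int_U\big(\mu-|J|-|sf|\,|\tr k|\big)\varphi^2\,dV_{\bar g}.
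\]
\end{prop}

\begin{proof}
The product data on $M\times\R$ have the same $\mu$, $J$ and $\tr k$ as $M$. Along the graph, with $\nu$ pointing down, we have $-\pa_t=\psi\nu-\bar\D f$ with $\psi=1/W$. Vertical translation does not change the expansion $\theta=sf$. Hence
\[
\cL\psi=\lan\bar\D f,\bar\D\theta\ran_{\bar g}=s|\bar\D f|^2\ge0 .
\]
By \eqref{variation},
\[
\tfrac12R_{\bar g}-\Div_{\bar g}X-|X|^2\ge\mu-|J|-|sf|\,|\tr k| .
\]
Multiply by $\varphi^2$, integrate by parts, and use $2\varphi\lan X,\bar\D\varphi\ran-|X|^2\varphi^2\le|\bar\D\varphi|^2$.
\end{proof}

\subsection{Size estimates}\label{sec:size}
A \emph{cube} is a copy $Q$ of $[0,1]^n$ with a smooth Riemannian metric. We write $\ell_i$ for the distance in $Q$ between the $i$-th pair of opposite faces.

For a connected three-dimensional domain $\Omega$, the \emph{Schoen--Yau radius} $\Rad(\Omega)$ is the supremum of the numbers $r$ with the following property. There is a simple closed curve $\Gamma$ with $\dist(\Gamma,\pa\Omega)>r$ which bounds a disc in $\Omega$, but bounds no disc in its own $r$-neighborhood.

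Let $\lambda_1$ denote the first Dirichlet eigenvalue of $-\Delta+\frac12R$.

\begin{prop}[\cite{HKKZ}, Theorem 1.4; \cite{SY83}, Theorem 1]\label{prop:size}
Let $\Lambda>0$.
\begin{enumerate}
\item If a cube has $\lambda_1\ge\Lambda$, then $\displaystyle\Lambda\le\frac{2n\pi^2}{n+1}\sum_{i=1}^n\ell_i^{-2}$.
\item If a three-dimensional domain $\Omega$ has $\lambda_1\ge\Lambda$, then $\Rad(\Omega)\le\pi\sqrt{3/(2\Lambda)}$.
\end{enumerate}
\end{prop}

Part (1) holds in all dimensions. It rests on Gromov's cube inequality as proved by Wang, Xie and Yu \cite{WXY}.

\section{Sublevel sets of the capillary blowdown limit}

\subsection{Expansion of the boundary}
Fix $\phi\in C^\infty(\hM)$ and let $f_s$ solve $\cJ(f_s)=sf_s-\phi$. By Proposition \ref{prop:exist} (2), there is a sequence $s_j\to0$ such that the functions $u_j=s_jf_{s_j}$ converge uniformly to a Lipschitz function $u$. Following \cite{Z}, we call $u$ a \emph{capillary blowdown limit}.

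A \emph{foot point} of a compact set $A\subset\hM$ is a point of $A$ that is nearest to some point outside $A$.

\begin{prop}\label{prop:level}
Suppose that $\min u<c<\max u$ and that $\{u=c\}$ has measure zero. Let $A$ be the closure of $\{u<c\}$. Then near each of its foot points, $A$ is a manifold with smooth boundary, and there
\[
\theta^-=c-\phi .
\]
\end{prop}

\begin{proof}
Translate the solutions by $c/s_j$ and consider their epigraphs
\[
E_j=\{(x,t)\in\hM\times\R:\ t>f_{s_j}(x)-c/s_j\}.
\]
The outward normal of $E_j$ is the downward normal of the graph. On $\pa E_j$ we have $u_j=c+s_jt$, so
\begin{equation}\label{eqEj}
\rH=\tr_{\pa E_j}k+c+s_jt-\phi\quad\text{on }\pa E_j .
\end{equation}
Extend this normal to $\hM\times\R$ by vertical translation. The result is a unit vector field whose divergence $\rH(f_{s_j})=\rK(f_{s_j})+u_j-\phi$ is bounded by a constant $C$ independent of $j$. By the divergence theorem, the perimeters satisfy
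\begin{equation}\label{almost}
P(E_j;U)\le P(F;U)+C\,|E_j\triangle F|
\end{equation}
for every bounded open set $U$ and every $F$ with $E_j\triangle F\Subset U$.

The function $f_{s_j}-c/s_j=(u_j-c)/s_j$ tends to $-\infty$ on $\{u<c\}$ and to $+\infty$ on $\{u>c\}$. Hence $E_j\to A\times\R$ in $L^1_{\rm loc}$.

We use two standard facts about sets satisfying \eqref{almost}; see \cite[Part III]{Ma}, and \cite[Appendix A]{Ei} for the Riemannian setting. First, an $L^1_{\rm loc}$ limit $E$ satisfies the same inequality, and its tangent cones minimize perimeter. Second, suppose a tangent cone of $E$ at a boundary point is a half-space. Then near that point $\pa E$ is a $C^{1,\alpha}$ graph, and for large $j$ the $\pa E_j$ are graphs that converge to it in $C^1$.

Let $y$ be a foot point of $A$. Every ball about $y$ meets both of the open sets $\{u<c\}$ and $\hM\setminus A$. So $(y,0)$ is a boundary point of $A\times\R$ in the measure theoretic sense. Moreover, $A\times\R$ misses an open ball that has $(y,0)$ on its boundary. A tangent cone at $(y,0)$ is thus a minimizing cone contained in a half-space, and so it equals that half-space.

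We may therefore pass to the limit in the weak form of \eqref{eqEj} near $(y,0)$. The $C^{1,\alpha}$ hypersurface $\pa A\times\R$ satisfies $\rH=\tr_{\pa A}k+c-\phi$ weakly there. It is smooth by Schauder theory.
\end{proof}

\subsection{Smoothing}
Smoothing of concave corners of trapped surfaces goes back to Kriele and Hayward \cite{KH}. For mean curvature, Gromov \cite{Gr} smooths singular minimizers by passing to equidistant hypersurfaces. The following lemma adapts these ideas to $\theta^-$.

\begin{lem}[Smoothing]\label{lem:smooth}
Let $A\subsetneq\hM$ be compact and nonempty, and let $\kappa>0$. Suppose that near each foot point $A$ is a manifold with smooth boundary, and that $\theta^-\le-3\kappa$ at each foot point. Then every neighborhood of $A$ contains a past trapped domain.
\end{lem}

\begin{proof}
For a smooth function $w$ with $\D w\ne0$, put $\nu=\D w/|\D w|$ and
\[
\Theta[w]=\tr_{\nu^\perp}\big(\D^2w-|\D w|\,k\big).
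\]
This is $|\D w|$ times the expansion $\theta^-$ of the sublevel sets of $w$. Let $d=\dist(\cdot,A)$. Take $\rho>0$ smaller than the injectivity radius, and so small that $\{d\le\rho\}$ is a proper subset of $\hM$ lying in the given neighborhood. Set $Z=\{\rho/4\le d\le\rho\}$.

\emph{Step 1: local barriers.} Let $x\in Z$, and let $\gamma$ be a shortest geodesic from a foot point $y$ to $x$. Bend $\pa A$ into $A$ near $y$. This gives a small hypersurface $S\subset A$, tangent to $\pa A$ at $y$, whose second fundamental form at $y$ exceeds that of $\pa A$ by $\frac{\kappa}{n-1}g$.

Since $\gamma$ is shortest, the index form of $\pa A$ along $\gamma$ is nonnegative. As $\gamma$ has no conjugate points, the index form of $S$ is positive definite. Hence $S$ has no focal point on $\gamma$, including the endpoint $x$. The normal distance $w$ from $S$ is therefore smooth near $\gamma$. Near $x$ it satisfies $|\D w|=1$ and $w\ge d$, with $w(x)=d(x)$.

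Along $\gamma$ we have $(\Delta w)'\le-\Ric(\gamma',\gamma')$, and the derivative of $\tr_{\nu^\perp}k$ is bounded in terms of $\D k$. Thus $\Theta[w](x)\le-2\kappa+C\rho$, where $C$ depends only on $g$ and $k$. We fix $\rho$ so that $C\rho<\kappa$.

Put $w_x=w+\dist(x,\cdot)^4-r^4/2$, where $r=r_x$ is small and $r^4\le\rho/10$. Then $w_x$ is smooth near $\bar B_{2r}(x)$, we have $w_x(x)<d(x)$, and
\begin{equation}\label{barrier}
\begin{gathered}
\tfrac12\le|\D w_x|\le2,\quad \Theta[w_x]\le-\kappa,\quad w_x\ge d-\rho/20\quad\text{on }\bar B_{2r}(x),\\
w_x\ge d+r^4/2\quad\text{on }\bar B_{2r}(x)\setminus B_r(x).
\end{gathered}
\end{equation}

\emph{Step 2: choice of the domain.} Choose $x_1,\dots,x_I$ so that the open sets $\{w_{x_i}<d\}\cap B_{r_{x_i}}(x_i)$ cover $Z$. Write
\[
w_i=w_{x_i},\quad r_i=r_{x_i},\quad D_i=\bar B_{2r_i}(x_i),\quad \xi_i=\D w_i,\quad \nu_i=\xi_i/|\xi_i| .
\]
For $z\in Z$ let $m(z)=\min\{w_i(z):z\in D_i\}$. Then $d-\rho/20\le m<d$. Take smooth cutoffs $0\le\chi_i\le1$ that are supported in $B_{2r_i}(x_i)$ and equal to $1$ on $B_{r_i}(x_i)$. For large $\beta$ define, near $Z$,
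\[
v_\beta=-\frac1\beta\log\sum_i\chi_ie^{-\beta w_i}.
\]
By \eqref{barrier}, an index attaining $m(z)$ has $\chi_i(z)=1$. Hence $m-\beta^{-1}\log I\le v_\beta\le m$ on $Z$.

The set $\{w_i=w_j,\ \xi_i\ne\xi_j\}$ is a smooth hypersurface. A point of it at which $\nu_i=-\nu_j$ is a critical point of the restriction of $w_i$. By Sard's theorem we can choose $c\in(\rho/2,3\rho/4)$ which is not a critical value of any of these restrictions. By compactness there is $\delta>0$, with $\delta<1$ and $\delta<r_i^4/4$ for all $i$, such that
\begin{equation}\label{nohead}
|\nu_i+\nu_j|\ge\delta\quad\text{on }D_i\cap D_j\cap\{|w_i-c|\le\delta\}\cap\{|w_j-c|\le\delta\}.
\end{equation}

Let $c_\beta$ be a regular value of $v_\beta$ with $|c_\beta-c|<\delta/4$. For large $\beta$ we have $v_\beta<c_\beta$ on $\{d=\rho/4\}$ and $v_\beta>c_\beta$ on $\{d=\rho\}$. Thus
\[
A_\beta=\{d\le\rho/4\}\cup\{z\in Z:v_\beta(z)\le c_\beta\}
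\]
is a domain with boundary $Z\cap\{v_\beta=c_\beta\}$. It remains to show that $\Theta[v_\beta]<0$ on $\pa A_\beta$ for large $\beta$.

\emph{Step 3: the expansion.} Below, constants are independent of $\beta$ and of the point, and $o(1)$ denotes a term that tends to zero uniformly as $\beta\to\infty$.

Let $z\in\pa A_\beta$. Then $|m(z)-c|\le\delta/2$ for large $\beta$. Call $i$ \emph{active} if $z\in D_i$ and $w_i(z)\le c+\delta$. An active index satisfies $|w_i(z)-c|\le\delta$ and $w_i(z)<d(z)+3\delta/2$. So $\chi_i=1$ near $z$, by \eqref{barrier}. Every other index with $z\in D_i$ has $w_i(z)\ge m(z)+\delta/2$. These indices change $\D v_\beta(z)$ and $\D^2v_\beta(z)$ only by $O(\beta e^{-\beta\delta/2})$.

From now on all sums run over active indices. Put $p_i=e^{-\beta w_i}/\sum_je^{-\beta w_j}$ and $\bar\xi=\sum p_i\xi_i$. Up to the exponentially small errors just mentioned,
\[
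\D v_\beta=\bar\xi,\qquad \D^2v_\beta=\sum p_i\D^2w_i-\beta\Big(\sum p_i\,\xi_i\otimes\xi_i-\bar\xi\otimes\bar\xi\Big).
\]
Let $\nu$ be the direction of $\D v_\beta(z)$, let $\xi_i^\perp$ be the part of $\xi_i$ orthogonal to $\nu$, and put $\sigma=\sum p_i|\xi_i^\perp|^2$. Then
\begin{equation}\label{Theta}
\Theta[v_\beta]=\sum p_i\tr_{\nu^\perp}\big(\D^2w_i-\lan\xi_i,\nu\ran k\big)-\beta\sigma+o(1).
\end{equation}
If $\lan\xi_i,\nu\ran\ge0$, then $|\nu_i-\nu|\le C|\xi_i^\perp|$, so the $i$-th trace in \eqref{Theta} is at most $-\kappa+C|\xi_i^\perp|$. The other traces are at most $C$. Let $q$ be the total weight $\sum p_i$ of the indices with $\lan\xi_i,\nu\ran<0$. We claim that
\begin{equation}\label{claim}
q\le C\sigma+o(1).
\end{equation}

Let $I_\pm$ be the set of active indices with $|\nu_i\mp\nu|<\delta/2$. An index outside $I_+\cup I_-$ has $|\xi_i^\perp|\ge\delta/8$, so these indices have total weight at most $C\sigma$. This proves \eqref{claim} when $I_-$ is empty. Otherwise $I_+$ is empty by \eqref{nohead}, and
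\[
0<|\D v_\beta|=\sum p_i\lan\xi_i,\nu\ran+o(1)\le-\frac14\sum_{i\in I_-}p_i+C\sigma+o(1).
\]
So \eqref{claim} holds in this case too.

Combining \eqref{Theta} and \eqref{claim} with the Cauchy--Schwarz inequality, we obtain
\[
\Theta[v_\beta]\le-\kappa+C\sqrt\sigma-(\beta-C)\sigma+o(1)\le-\kappa+\frac{C^2}{4(\beta-C)}+o(1).
\]
This is negative for large $\beta$.
\end{proof}

\section{Existence of trapped domains}
The goal of this section is the following theorem.

\begin{thm}[Condensation of matter]\label{thm:main}
Let $(M,g,k)$ be an initial data set of dimension $n\ge3$, and let $\Omega\subset M$ be one of the following.
\begin{enumerate}
\item A smoothly embedded cube satisfying \eqref{cube}.
\item For $n=3$, a connected domain with $\mu-|J|\ge\Lambda>0$ on $\Omega$ and $\Rad(\Omega)>\pi\sqrt{3/(2\Lambda)}$.
\end{enumerate}
Then the interior of $\Omega$ contains a trapped domain. If $\tr k\ge0$ on $\Omega$, it contains a past trapped domain. If $\tr k\le0$ on $\Omega$, it contains a future trapped domain.
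\end{thm}

\begin{rmk}
\begin{enumerate}
\item Suppose that $n\le7$ and that $\Omega$ lies inside a compact data set satisfying \eqref{untrapped}. By \cite{AM,Ei}, there is then an apparent horizon between the trapped domain and the boundary. So Theorem \ref{thm:main} contains the horizon existence statements of \cite{SY83} and \cite[Corollary 1.6]{HKKZ}, apart from the case of equality in the size condition.
\item In a flat three-dimensional Friedmann slice we have $\mu=3\mathcal H^2$. A Euclidean cube of side $\ell$ satisfies \eqref{cube} when $\ell\mathcal H>\pi\sqrt{3/2}\approx3.85$, and it contains a trapped round ball when $\ell\mathcal H>2$. We do not claim that the constant in \eqref{cube} is optimal.
\end{enumerate}
\end{rmk}

\subsection{One-sided barriers}

\begin{thm}\label{thm:barrier}
Let $(M,g,k)$ be a noncompact initial data set, let $D\subset M$ be compact, and let $\eps>0$.
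\begin{enumerate}
\item If $M$ contains no past trapped domain, there is a smooth function $f_-$ near $D$ with $\cJ(f_-)\ge-\eps$.
\item If $M$ contains no future trapped domain, there is a smooth function $f_+$ near $D$ with $\cJ(f_+)\le\eps$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{sym} it suffices to prove (1). Since $M$ is noncompact, there is a connected domain $N$ with $D\subset\Int N$. Let $\hM$ be a closed extension of $N$. Take $r$ smaller than the injectivity radius of $\hM$ and than $\dist(D,\hM\setminus\Int N)$. Choose a smooth function $\phi\ge0$ which vanishes near $D$ and equals $C_r+1$ on the closed $r$-neighborhood of $\hM\setminus\Int N$.

Let $u=\lim s_jf_{s_j}$ be a capillary blowdown limit for this forcing term. By Lemma \ref{lem:local},
\begin{equation}\label{outside}
u\ge1\quad\text{on }\hM\setminus\Int N .
\end{equation}

We claim that $u\ge0$ everywhere. If not, choose $c\in(\min u,0)$ such that $\{u=c\}$ has measure zero; only countably many values are excluded. By \eqref{outside}, the closure $A$ of $\{u<c\}$ lies in $\Int N$. By Proposition \ref{prop:level}, its boundary is smooth near each foot point and satisfies $\theta^-=c-\phi\le c<0$ there. Lemma \ref{lem:smooth} then gives a past trapped domain in $\Int N\subset M$, contrary to assumption.

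Thus $s_jf_{s_j}\ge-\eps$ for large $j$. Near $D$ we have $\phi=0$, and so $\cJ(f_{s_j})=s_jf_{s_j}\ge-\eps$.
\end{proof}

Theorem \ref{thm:barrier} already localizes a criterion of Eardley \cite{Ea}, who obtained a horizon in asymptotically flat data from a region that collapses quickly. Burnett \cite{Bu} proposed that such a region should itself contain a future trapped region, with no asymptotic condition, and gave a conditional argument.

\begin{cor}
Let $p(x)=\max\{\tr k-k(\eta,\eta):\eta\in T_xM,\ |\eta|\le1\}$. If a connected domain $\Omega$ satisfies $|\pa\Omega|+\int_\Omega p<0$, then its interior contains a future trapped domain.
\end{cor}

\begin{proof}
The inequality persists for the domain $\Omega'$ obtained by removing a thin collar from $\Omega$. Suppose that $\Int\Omega$ contains no future trapped domain. For each $\eps>0$, Theorem \ref{thm:barrier} (2) gives a vector field $\eta$ on $\Omega'$ with $|\eta|\le1$ and $\Div\eta\le p+\eps$. Integration gives $-|\pa\Omega'|\le\int_{\Omega'}p+\eps|\Omega'|$, which is false for small $\eps$.
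\end{proof}

\subsection{Regularized solutions with small capillary term}

\begin{prop}\label{prop:patch}
Let $M$ be noncompact and $D\subset M$ compact. Suppose that $\cJ(f_-)\ge-\eps$ and $\cJ(f_+)\le\eps$ near $D$, where $f_\pm$ are smooth and $\eps>0$. Then there are $s>0$ and a smooth function $f$ near $D$ with
\[
\cJ(f)=sf,\qquad |sf|\le3\eps .
\]
\end{prop}

\begin{proof}
Take a closed extension $\hM$ of a connected domain whose interior contains $D$. After multiplying by a cutoff, we may assume that $f_\pm\in C^\infty(\hM)$ and that the two inequalities hold on an open set $U\supset D$. Let $\zeta:\hM\to[0,1]$ be smooth, with $\zeta=0$ near $D$ and $\zeta=1$ outside $U$. Let $B>0$ bound $|f_\pm|$ and $|\cJ(f_\pm)|$ on $\hM$. Put
\[
s=\eps/B,\qquad w_-=f_--2B,\qquad w_+=f_++2B .
\]
Then $w_-\le-B$, and $\cJ(w_-)=\cJ(f_-)$ by \eqref{sym}. Hence
\begin{align*}
(s+\zeta)w_-&\le-\eps\le\cJ(w_-)&&\text{on }U,\\
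(s+\zeta)w_-&\le-B\le\cJ(w_-)&&\text{on }\hM\setminus U.
\end{align*}
In the same way, $\cJ(w_+)\le(s+\zeta)w_+$ on $\hM$.

By Proposition \ref{prop:exist}, the solution of $\cJ(f)=(s+\zeta)f$ on $\hM$ satisfies $w_-\le f\le w_+$. Thus $|sf|\le3sB=3\eps$. Since $\zeta=0$ near $D$, we are done.
\end{proof}

The next theorem allows Riemannian size estimates to be applied to any data without trapped domains.

\begin{thm}\label{thm:spectral}
Let $(M,g,k)$ be a noncompact initial data set with no past trapped domain. Suppose also that $M$ has no future trapped domain, or that $\tr k\ge0$. Then for every compact $D\subset M$ and every $\eps>0$ there is a smooth metric $\bar g\ge g$ on a neighborhood $U$ of $D$ such that
\[
\int_U\Big(|\bar\D\varphi|^2+\tfrac12R_{\bar g}\varphi^2\Big)dV_{\bar g}\ge\int_U\big(\mu-|J|-\eps\big)\varphi^2\,dV_{\bar g}
\]
for all $\varphi\in C_c^\infty(U)$.
\end{thm}

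\begin{proof}
Choose $\eps'>0$ with $3\eps'|\tr k|\le\eps$ near $D$. Theorem \ref{thm:barrier} (1) gives $f_-$ with $\cJ(f_-)\ge-\eps'$. If there is no future trapped domain, part (2) gives $f_+$ with $\cJ(f_+)\le\eps'$. If $\tr k\ge0$, take $f_+=0$, for which $\cJ(f_+)=-\tr k\le0$. Let $f$ be given by Proposition \ref{prop:patch}. The metric $\bar g=g+df\otimes df$ has the required property by Proposition \ref{prop:SY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement for $\tr k\le0$ follows from the one for $\tr k\ge0$ by changing the sign of $k$. If one of the other two statements fails, then Theorem \ref{thm:spectral} applies to the noncompact data set $\Int\Omega$. We derive a contradiction.

In case (1), let $\Lambda=\min_\Omega(\mu-|J|)$ and identify $\Omega$ with $[0,1]^n$. Put $D=[\delta,1-\delta]^n$. A path in $D$ between opposite faces extends to such a path in $\Omega$ by two coordinate segments. So the face distances of $(D,g)$ are at least $\ell_i-C\delta$, and the same is true for any metric $\bar g\ge g$. For the metric of Theorem \ref{thm:spectral}, we have $\lambda_1(D,\bar g)\ge\Lambda-\eps$. Proposition \ref{prop:size} (1) gives
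\[
\Lambda-\eps\le\frac{2n\pi^2}{n+1}\sum_{i=1}^n(\ell_i-C\delta)^{-2}.
\]
For small $\eps$ and $\delta$ this contradicts \eqref{cube}.

In case (2), choose $r>\pi\sqrt{3/(2\Lambda)}$ and a curve $\Gamma$ as in the definition of $\Rad(\Omega)$. Remove a thin collar from $\Omega$ to obtain a domain $D$ with $\dist(\Gamma,\pa D)>r$. Then $\Gamma$ still bounds a disc in $D$. Since $\bar g\ge g$, the $r$-neighborhood of $\Gamma$ for $\bar g$ lies in the one for $g$. Hence $\Rad(D,\bar g)\ge r$. Proposition \ref{prop:size} (2) gives $r\le\pi\sqrt{3/(2(\Lambda-\eps))}$, which is false for small $\eps$.
\end{proof}

\section{Singularities of open universes}
In this section $(\fM,\fg)$ is a globally hyperbolic spacetime of dimension $n+1\ge4$ that satisfies the null energy condition. We let $(M,g,k)$ be the data induced on a smooth spacelike Cauchy hypersurface. An \emph{immersed cube} is an immersion $[0,1]^n\to M$, equipped with the pulled back data.

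\subsection{The singularity theorem}

\begin{thm}\label{thm:sing}
Suppose that $M$ is noncompact or has infinite fundamental group, and that $M$ contains an immersed cube $Q$ satisfying \eqref{cube}. Then $\fM$ is null geodesically incomplete. If $\tr k\ge0$ on $Q$, it is past null incomplete. If $\tr k\le0$ on $Q$, it is future null incomplete.
\end{thm}

We need Penrose's theorem for immersed domains. This variant is standard (cf. \cite{EGP,GL}), and we recall the argument.

\begin{lem}[cf. \cite{P}]\label{lem:penrose}
Suppose that $M$ is noncompact. Let $\iota:A\to M$ be an immersion of a compact $n$-manifold with boundary such that $\theta^+<0$ on $\pa A$. Then $\fM$ is future null incomplete.
\end{lem}

\begin{proof}
Let $F=\iota(A)$. By global hyperbolicity, $\mathcal B=\pa J^+(F)$ equals $J^+(F)\setminus I^+(F)$. It is a nonempty closed achronal topological hypersurface. Its projection to $M$ along a timelike vector field is injective, and hence open. Since $M$ is connected and noncompact, $\mathcal B$ is noncompact.

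Each point of $\mathcal B\setminus F$ is the end of a null geodesic in $\mathcal B$ that starts at some $\iota(y)$. This geodesic does not meet $I^+(F)$. By the first variation formula, $y\in\pa A$ and the initial velocity can be normalized to $\mathbf n+\nu$. For the same reason, there is no focal point of $\pa A$ before its end.

Let $\theta^+\le-\kappa<0$ on $\pa A$, and suppose that all these normal geodesics are future complete. By the Raychaudhuri equation, each has a focal point at affine parameter at most $(n-1)/\kappa$. Then $\mathcal B$ lies in the union of $F$ and a continuous image of $\pa A\times[0,(n-1)/\kappa]$. So $\mathcal B$ is compact, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Since $\fM$ is diffeomorphic to $\R\times M$, its universal cover is globally hyperbolic, with the noncompact universal cover $\tilde M$ as a Cauchy hypersurface. The immersion of the cube lifts to $\tilde M$. Apply Theorem \ref{thm:main} to the pulled back data on a slightly smaller cube, which still satisfies \eqref{cube}. This gives a trapped domain immersed in $\tilde M$, with the stated time orientation if $\tr k$ has a sign on $Q$. Lemma \ref{lem:penrose}, or its time reverse, gives an incomplete null geodesic in the cover. Its projection to $\fM$ is incomplete.
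\end{proof}

\begin{rmk}
None of the three main hypotheses can be dropped.
\begin{enumerate}
\item De Sitter space is complete and its slices contain cubes satisfying \eqref{cube}, but these slices are spheres.
\item The simply connected Nariai spacetime is complete and has slices $\R\times S^{n-1}$ with $J=0$ and constant $\mu>0$, but it contains no large cube.
\item The metric $-dt^2+\cosh^2t\,|dx|^2$ on $\R\times\R^n$ is null complete and its slices with $t\neq0$ contain cubes satisfying \eqref{cube}, but it violates the null energy condition.
\end{enumerate}
\end{rmk}

\subsection{Universes with density bounded below}
The density hypothesis in the next two corollaries holds, for example, if the cosmological constant is positive and the matter satisfies the dominant energy condition. The strong energy condition is not needed, so inflationary matter is allowed. The slice may expand in some places and contract in others.

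\begin{cor}\label{cor:open}
Suppose that $\inf_M(\mu-|J|)>0$ and that $g\ge g_0$, where $g_0$ is a complete metric of nonpositive sectional curvature on $M$. Then $\fM$ is null geodesically incomplete. If $\tr k\ge0$, it is past null incomplete.
\end{cor}

\begin{proof}
The exponential map $\R^n\to M$ of $g_0$ at a point is a covering map that does not decrease lengths. So the universal cover of $M$ is noncompact, and $[-L,L]^n$ is an immersed cube with $\ell_i\ge2L$. It satisfies \eqref{cube} for large $L$, and Theorem \ref{thm:sing} applies.
\end{proof}

\begin{rmk}
Corollary \ref{cor:open} covers every slice that is bi-Lipschitz to Euclidean or hyperbolic space, with arbitrary bi-Lipschitz constant and no bound on curvature or on $k$. It also covers every metric on a closed manifold that admits a nonpositively curved metric. In the closed case, incompleteness is classical under the additional null generic condition, because the universal cover contains a null line.
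\end{rmk}

In the physical dimension we can describe the slices of the nonsingular models.

\begin{cor}
Let $n=3$, let $g$ be complete, and suppose that $\mu-|J|\ge\Lambda>0$ on $M$. If $\fM$ is null geodesically complete, then one of the following holds.
\begin{enumerate}
\item $M$ is closed and has finite fundamental group.
\item For every $r>\pi\sqrt{3/(2\Lambda)}$, each simple closed curve in the universal cover $\tilde M$ bounds a disc in its $r$-neighborhood.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that both fail. Then $\tilde M$ is noncompact, and for some such $r$ there is a simple closed curve $\Gamma\subset\tilde M$ that bounds no disc in its $r$-neighborhood. By completeness, the closure of this neighborhood is compact. Choose a connected domain $\Omega$ whose interior contains this closure and a disc bounded by $\Gamma$. Then $\Rad(\Omega)\ge r$. By Theorem \ref{thm:main} (2), $\tilde M$ contains a trapped domain. Lemma \ref{lem:penrose}, or its time reverse, now contradicts null completeness.
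\end{proof}

In case (2), the components of the distance spheres of $\tilde M$ have uniformly bounded diameter \cite[Section 10]{GrL}. Thus a nonsingular universe of this kind is either spatially closed with finite fundamental group, like de Sitter space, or one-dimensional at large scales, like the Nariai spacetime.

\end{document}
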